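\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\A}{{\cal A}}
\newcommand{\E}{{\cal E}}
\newcommand{\G}{{\cal G}}
\newcommand{\HH}{{\cal H}}
\newcommand{\Ad}{\mathop{\rm Ad}}
\newcommand{\id}{{\rm id}}
\newcommand{\step}[1]{\medskip\noindent$\bullet$~#1\par\noindent}

\title{\Large{\bf MASS GAP AND VERTEX OPERATORS OF\\
YANG-BAXTER SPIN CHAINS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the infinite spin chain attached to an arbitrary regular unitary
solution $R(u)$ of the Yang-Baxter equation with additive spectral parameter.
We prove that if $R(u)$ has a real period, then every periodic ground state
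has a spectral gap, with an explicit lower bound.
This covers every Hermitian chain whose $R$-matrix is elliptic or is rational
in $e^{iu}$, including those of quantum affine superalgebras.
We prove that there is no massive vacuum if $R(u)$ tends to the permutation
up to diagonal phases, as for the Takhtajan-Babujian chains of all spins.
We show that a smooth deformation of periodic solutions moves the ground
states by an automorphism, so that they can be read off from the crystal limit.
We construct the corner transfer matrix and the vertex operators
of every massive vacuum.
\end{abstract}

\section{Introduction}

The vertex operator method expresses correlation functions of solvable
lattice models as traces over infinite dimensional representations
\cite{DFJMN, JM}. With such traces in view, Kojima \cite{Kojima} built
screened vertex operators of $U_q(\widehat{sl}(N|1))$ for the typical
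representation $V_\alpha$. The method grew out of Baxter's corner transfer
matrix \cite{Baxter}, and it rests on assumptions about the lattice model itself:
(1) one vacuum serves for all values of the spectral parameter, and the corner
transfer matrix and the half transfer matrices exist in its representation,
(2) the model is massive, and
(3) its vacua are those seen in the crystal limit \cite{KMN}.

In this paper we derive these statements from the Yang-Baxter equation.
Let $R(u)$ be a solution which is unitary for real $u$, with $R(0)=1$, and let
$h=iR'(0)$ be the Hamiltonian density. Our main result says that
{\it a real period forces a mass gap}. If $R(p)$ is a scalar for some $p>0$,
then in every periodic ground state the nonzero spectrum of the Hamiltonian
is bounded below by
\begin{equation*}
\frac{\pi c}{e^{cp/2}-1},\qquad c=2e\|h\|
\end{equation*}
(theorem \ref{thm:gap}). In the opposite direction, there is no massive vacuum
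if $R(u)$ tends to the permutation, up to diagonal phases, as $u\to\infty$
(theorem \ref{thm:massless}). Statement (1) is proved in theorems
\ref{thm:lorentz} and \ref{thm:vertex}, and statement (3) in
theorem \ref{thm:deform}.
We use no Bethe ansatz, no crossing symmetry, no positivity of Boltzmann
weights and no small parameter. Superalgebras, non-perfect crystals and
elliptic models of any rank are therefore treated together.

For many individual models the presence or absence of a gap was predicted long
ago by the Bethe ansatz, under hypotheses on the Bethe roots
\cite{JKM, Takhtajan, Babujian}. The rigorous results known to us use special
features of a model: free fermions \cite{LSM}, frustration free ground states
\cite{KN, FN}, real Bethe roots \cite{Kozlowski}, or loop representations
\cite{ADW, Ryan}. The Lieb-Schultz-Mattis argument \cite{LSM, AL} applies to
half-odd-integer spin and leaves dimerization open.
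Etingof \cite{Etingof} constructed the half-infinite XXZ chain from vertex
operators as a formal series in $q$.
We know of no earlier criterion for a gap which applies to a general
solution of the Yang-Baxter equation.

Several ingredients come from earlier work.
The corner transfer matrix was interpreted formally as a Lorentz boost in
\cite{Tetelman, SW, Thacker}, and Araki \cite{Araki} studied the boost of the
XY model rigorously. The use of periodicity to obtain an integer spectrum is
Baxter's \cite{Baxter}. Quasi-locality of logarithmic derivatives of transfer
matrices was found for the Heisenberg chain, in the Hilbert-Schmidt sense, in
\cite{IMP}. Joining two half chains and using a finite propagation speed to
bound a conserved current is close to an argument of Doyon \cite{Doyon}.
Our deformation argument is a form of quasi-adiabatic continuation
\cite{HW, BMNS}.
The new step is the following. The higher Hamiltonian $H(u)$ is the energy
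current of the evolution defined by the transfer matrix, and this evolution
moves observables in one direction only. This forces $H(u)\geq 0$ in every
periodic ground state, and leads to the inequality $H(u)\leq e^{c|u|}H(0)$.

The plan of the paper is the following.
In section 2 we fix the class of $R$-matrices and collect facts on ground states.
In section 3 we construct the transfer matrix and the corner transfer matrix of
the infinite chain. In section 4 we state and prove the results on the mass gap.
In section 5 we construct the vertex operators. In section 6 we give examples.
Appendix A contains two propagation estimates.

\section{Yang-Baxter spin chain}

This section fixes the setting. Throughout, $V$ is a Hilbert space with
$2\leq \dim V<\infty$. For an operator $X$ on $V\otimes V$ we write $X_j$ for
its action on the sites $j,j+1$. We write $\Ad U(A)=UAU^{-1}$.

\subsection{$R$-matrix}

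We use the braid form of the $R$-matrix, often denoted by $\check{R}$.

\begin{dfn}
A unitary $R$-matrix is a smooth map $u\mapsto R(u)$ from ${\bf R}$ to the
unitary operators on $V\otimes V$ such that $R(0)=1$ and
\begin{equation}
R_1(u)R_2(u+w)R_1(w)=R_2(w)R_1(u+w)R_2(u).\label{YBE}
\end{equation}
Its Hamiltonian density is $h=iR'(0)$.
We say that $R$ has the period $p>0$ if $R(p)$ is a scalar.
We say that $R$ has the limit $B$, where $B$ is unitary, if
$\Ad R(u)\to \Ad B$ as $u\to+\infty$.
\end{dfn}

The substitution $u\to-u$ changes the sign of $h$, so both the ferromagnetic and
the antiferromagnetic chain are included. We fix $c>0$ with $c\geq 2e\|h\|$.
The derivative of (\ref{YBE}) at $w=0$ is Sutherland's equation \cite{Sutherland},
\begin{equation}
i(R_1'R_2-R_1R_2')=R_1R_2h_1-h_2R_1R_2.\label{Suth}
\end{equation}
For meromorphic solutions, unitarity only requires a Hermitian Hamiltonian.

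\begin{prop}\label{prop:unitary}
Let $R(u)$ be a meromorphic solution of (\ref{YBE}) on ${\bf C}$ with $R(0)=1$
and $h=iR'(0)$ Hermitian. After multiplication by a scalar function on ${\bf R}$,
it is a unitary $R$-matrix with the same $h$.
If it is doubly periodic up to scalar factors, then it has a period.
If it is rational in $u$, or in $e^{au}$ for some $a\in{\bf C}^*$, then it has a
period or a limit.
\end{prop}

\noindent{\it Proof.}
The function $\widetilde{R}(u)=(R(\bar{u})^*)^{-1}$ is a solution with the same $h$.
Near $0$ we multiply it by a scalar $1+O(u^2)$ so that $\det\widetilde{R}=\det R$.
Suppose $R-\widetilde{R}=Xu^n+\cdots$ with $n\geq 2$. Then ${\rm tr}X=0$.
The coefficient of $u^{n-1}$ in (\ref{Suth}) gives $X_1=X_2$, so $X$ is a scalar
and $X=0$. Hence $R(\bar{u})^*R(u)$ is a scalar function.
We remove the real zeros and poles of $R$ by a real factor. The scalar is then
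positive on ${\bf R}$, and we divide by its square root.

The same identity shows that the group of complex periods of $R$, up to scalar
factors, is stable under complex conjugation. So it contains a positive number
unless it lies in $i{\bf R}$. In the last assertion this leaves the functions
which are rational in $u$, or in $e^{au}$ with $a$ real. These have a limit.
\hfill$\square$

\subsection{Ground state}

Let $\A$ be the $C^*$-algebra $\bigotimes_{j\in{\bf Z}}{\rm End}V$, let $\A_I$ be
the subalgebra of the sites in $I$, and let $\tau$ be the shift $j\to j+1$.
We write $a_j=\tau^j(a)$ and identify $h$ with $h_0$.
An element is {\it local} if it lies in some $\A_{[-r,r]}$.
It is {\it localized} if its distance from $\A_{[-r,r]}$ is $O(e^{-\mu r})$ for
some $\mu>0$. The localized elements form a $*$-algebra $\E$.
A family of elements is localized if it is norm continuous and this bound is
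uniform on compact sets of parameters. For $a=a^*\in\E$ we set
\begin{equation}
\delta_a(A)=i\sum_{j\in{\bf Z}}[a_j,A]\qquad(A\in\E).
\end{equation}
A state $\omega$ is a {\it ground state of $a$} if $-i\omega(A^*\delta_a(A))\geq 0$
for all $A\in\E$. A state is {\it invariant} if it is fixed by $\tau$, and
{\it periodic} if it is fixed by some positive power of $\tau$.
We write $\bar{\omega}$ for the average of the translates of a periodic state.
We use two standard facts.

\medskip\noindent
(A) {\it Dynamics} \cite{LR, NSY}.
Let $a(s)$ be a localized family of Hermitian elements. For $A\in\E$ the equation
$\partial_sA(s)=\delta_{a(s)}A(s)$, $A(0)=A$, has a unique localized solution
$\sigma_s(A)$. The $\sigma_s$ extend to automorphisms of $\A$ commuting with $\tau$.
They and their inverses send localized families to localized families, also when
$a$ depends on further parameters. The same holds for the equation
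$\partial_s\sigma_s=\sigma_s\delta_{a(s)}$.
Each $\sigma=\sigma_s$ has a finite speed $w$: for every $A\in\A$ the distance
from $\sigma^n(A)$ to $\A_{[-wn,wn]}$ tends to $0$.
For constant $a$ we write $\sigma_s=e^{s\delta_a}$. Its derivative with respect
to $a$ is given by Duhamel's formula.

\medskip\noindent
(B) {\it Variational principle} \cite[Proposition 5.3.19, Theorem 6.2.58]{BR}.
A periodic state $\omega$ is a ground state of $a$ if and only if
$\bar{\omega}(a)\leq\phi(a)$ for every invariant state $\phi$.
In that case $e^{s\delta_a}$ fixes $\omega$. In the GNS representation, with
cyclic vector $\Omega$, it is implemented by $e^{isH_a}$, where $H_a\geq 0$ and
\begin{equation}
H_aA\Omega=-i\delta_a(A)\Omega\qquad(A\in\E).
\end{equation}

The invariant subspace $\E\Omega$ is a core for each $H_a$. Inequalities between
these operators are meant as inequalities of forms, and it suffices to check
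them on $\E\Omega$.

\begin{dfn}
We denote by $\G$ the set of periodic ground states of $h$, and by
$\varepsilon_0$ the common value of $\bar{\omega}(h)$ on $\G$.
For $\omega\in\G$ we call $H=H_h$ the Hamiltonian.
We call $\omega$ a massive vacuum if $0$ is a simple isolated eigenvalue of $H$.
\end{dfn}

By (B), the set $\G$ contains every limit of translation invariant ground
states of finite rings.

\begin{lem}\label{lem:zero}
Let $a=a^*\in\E$. Then $\delta_a=0$ if and only if $\phi(a)$ is the same for all
invariant states $\phi$. If an automorphism $\sigma$ preserves $\E$ and commutes
with $\tau$ and $\delta_a$, then $\phi(\sigma(a))=\phi(a)$ for all invariant $\phi$.
\end{lem}

\noindent{\it Proof.}
If $\delta_a=0$, every invariant state is a ground state, and (B) applies.
Conversely, if $\phi(a)$ is constant, the tracial state is a ground state of both
$a$ and $-a$. So $H_a=0$ in its representation, and $\delta_a=0$ because the trace
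is faithful. In the last assertion we have $\delta_{\sigma(a)-a}=0$. So
$\phi(\sigma(a)-a)$ is constant, and it vanishes for the trace.
\hfill$\square$

\section{Corner transfer matrix}

In this section we realize the transfer matrix and the corner transfer matrix
as automorphisms of $\A$, for every real value of the spectral parameter.

\subsection{Transfer matrix and boost}

We set
\begin{equation}
M_{l,n}(u)=R_l(u)R_{l+1}(u)\cdots R_n(u),\qquad g(u)=iR'(u)R(u)^*.
\end{equation}
Up to a cyclic permutation of the factors, $M_{l,n}$ is the monodromy matrix.
The operator $g(u)$ is Hermitian and $g(0)=h$.

\begin{thm}\label{thm:ctm}
For every $u\in{\bf R}$ the limits
\begin{align}
&\gamma_u^{(l)}=\lim_{n\to\infty}\Ad M_{l,n}(u)^*,&
&\gamma_u=\lim_{l\to-\infty}\gamma_u^{(l)},\\
&\beta_u^{(l)}=\lim_{n\to\infty}\Ad\exp\Big(iu\sum_{j=l}^n(j-l+1)h_j\Big),&
&\beta_u=\lim_{n\to\infty}\Ad\exp\Big(iu\sum_{|j|\leq n}jh_j\Big)
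\end{align}
exist pointwise in norm, and are automorphisms of $\A$ and of $\E$. Set
\begin{equation}
\tau_u=\gamma_u\tau,\qquad h(u)=\gamma_u^{(0)}(g_0(u)),\qquad
\nu(w,u)=\int_w^uh(s)\,ds.
\end{equation}
Then $h(u)$ and $h'(u)$ are localized families in $\A_{[0,\infty)}$, $h(0)=h$, and
\begin{align}
&\tau_u=\beta_u\tau\beta_{-u},\qquad
\gamma_u^{(l)}=\beta_u^{(l)}\beta_{-u}^{(l+1)},\label{ctm1}\\
&\tau_u(h_j)=h_j+h_{j+1}(u)-h_j(u),\qquad
\tau_u(\A_{[j,\infty)})\subset\A_{[j,\infty)},\label{ctm2}\\
&\beta_s\delta_{h(u)}\beta_{-s}=\delta_{h(u+s)},\label{ctm3}\\
&\gamma_u\gamma_w^{-1}=e^{\delta_{\nu(w,u)}}.\label{ctm4}
\end{align}
All the automorphisms $\tau_u$, $e^{t\delta_{h(u)}}$ and $e^{t\delta_{\nu(w,u)}}$
commute with each other.
\end{thm}

Thus $\tau_u$ is conjugation by the transfer matrix, $\sum_jh_j(u)$ is its
logarithmic derivative, and the one parameter group $\beta_u$ is the boost.

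\subsection{Proof}

\step{Factorization of the monodromy matrix.}
Write $M=M_{l,n}$ and $G_j=M_{j,n}^*g_jM_{j,n}$. Then $iM^*M'=\sum_{j=l}^nG_j$.
The term $h_{j+1}$ commutes with $R_k$ for $k<j$, and $h_j$ commutes with $R_k$ for
$k>j+1$. So (\ref{Suth}) gives
\begin{equation}
M^*h_{j+1}M=h_j+G_{j+1}-G_j\qquad(l\leq j<n).\label{finite}
\end{equation}
We multiply by $j$ and sum over $j$. Since $G_l=M^*g_lM$, we obtain
\begin{equation}
iM'=MK^+-K^-M,\quad
K^+=\sum_{j=l}^{n-1}jh_j+nG_n,\quad
K^-=(l-1)g_l+\sum_{j=l+1}^n(j-1)h_j.
\end{equation}
Hence
\begin{equation}
M=XY,\qquad X'=iK^-X,\quad Y'=-iYK^+,\quad X(0)=Y(0)=1.\label{factor}
\end{equation}
Note that $G_n=R_n^*g_nR_n$ acts on the sites $n,n+1$ only.
So $K^\pm$ are nearest neighbour Hamiltonians whose $j$-th term has norm at most
$J(|j|+1)$. For $u$ in a compact set, $J$ does not depend on $u,l,n$.

\step{Existence of the limits, and proof of (\ref{ctm1}) and (\ref{ctm2}).}
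Lemma \ref{lem:A2} applies to the evolutions defining $\beta_u$ and $\beta_u^{(l)}$.
By (\ref{factor}) it applies to $\Ad M^*$ as well.
It shows that all the limits exist, that they preserve $\E$, and that on local
elements the convergence is exponential, locally uniformly in $u$.
It also shows that the terms of $K^\pm$ at a receding end do not affect the limit.
As $n\to\infty$ and $l\to-\infty$ we get $\Ad Y^*\to\beta_u$ and
$\Ad X^*\to\tau\beta_{-u}\tau^{-1}$. This is the first formula of (\ref{ctm1}).
For $l=1$ the term $(l-1)g_l$ is absent, and we get the second formula.
The other $l$ follow by translation. In particular $\gamma_u$ and $\gamma_u^{(l)}$
are invertible.

The first formula of (\ref{ctm2}) is the limit of (\ref{finite}).
The second holds because $\gamma_u=\gamma_u^{(j)}$ on $\A_{[j+1,\infty)}$.

\step{The family $h(u)$.}
The increment $M_{0,n}^*g_0M_{0,n}-M_{0,n-1}^*g_0M_{0,n-1}$ lies in $\A_{[0,n+1]}$.
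On a compact interval it is $O(e^{-\mu n})$ and its second derivative is $O(n^2)$.
By Taylor's formula its first derivative is $O(ne^{-\mu n/2})$.
So $h(u)$ and $h'(u)$ are localized families.
The same argument applies to the derivative in any further parameter on which
$R$ depends smoothly.

\step{Proof of (\ref{ctm3}) and (\ref{ctm4}).}
Let $A$ be local and take $l$ to the left of its support. We have
$\partial_u(M^*AM)=i\sum_{j=l}^n[G_j,M^*AM]$.
Here $G_j\in\A_{[j,\infty)}$, and $M^*AM$ is localized uniformly in $n$.
So we may let $n\to\infty$ term by term. Then we let $l\to-\infty$, and obtain
\begin{equation}
\partial_u\gamma_u(A)=\delta_{h(u)}\gamma_u(A).\label{ode}
\end{equation}
Thus $\gamma_u$ is the dynamics (A) generated by $h(u)$, and (\ref{ode}) holds on $\E$.
By (\ref{ctm1}) we have $\beta_s\tau_u\beta_{-s}=\tau_{u+s}$.
Its derivative in $u$ gives (\ref{ctm3}).

Since $\tau_u$ commutes with $\tau_0=\tau$, conjugation by $\beta_s$ shows that all
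the $\tau_u$ commute. By (\ref{ode}), $\tau_s$ commutes with each $\delta_{h(u)}$.
Hence it commutes with $e^{t\delta_a}$ for $a=h(u)$ and $a=\nu(w,u)$.
Differentiating in $s$, we see that $e^{t\delta_a}$ commutes with each
$\delta_{h(s)}$, and therefore with all these flows. Duhamel's formula now gives
$\partial_ue^{\delta_{\nu(w,u)}}=\delta_{h(u)}e^{\delta_{\nu(w,u)}}$.
Comparison with (\ref{ode}) proves (\ref{ctm4}).
\hfill$\square$

\section{Mass gap}

This section contains the main results. We state them first.

\subsection{Mass gap}

\begin{thm}\label{thm:lorentz}
Let $R$ be a unitary $R$-matrix and $\omega\in\G$. For every real $u$, the state
$\omega$ is a ground state of $h(u)$, $\omega\circ\gamma_u=\omega$, and
$\omega\circ\beta_u\in\G$. The operators $H(u)=H_{h(u)}$ satisfy
\begin{equation}
0\leq H(u)\leq e^{c|u-w|}H(w)\qquad(u,w\in{\bf R}).\label{harnack}
\end{equation}
If $\omega$ is a massive vacuum, then $\omega\circ\beta_u=\omega$.
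\end{thm}

\begin{thm}\label{thm:gap}
Suppose that $R$ has the period $p$. Then for every $\omega\in\G$,
\begin{equation}
{\rm Spec}\,H\subset\{0\}\cup\Big[\frac{\pi c}{e^{cp/2}-1},\,\infty\Big).\label{gap}
\end{equation}
\end{thm}

The eigenvalue $0$ need not be simple. Indeed $R(u)=e^{-iuh}$ is allowed for any
diagonal $h$ with integer entries, and such a classical chain can have many
ground states. Corollary \ref{cor:crystal} gives a criterion for simplicity.

\begin{thm}\label{thm:massless}
Suppose that $R$ has the limit $B$.\\
(i) For any massive vacuum, $\Omega$ is an eigenvector of every $R_j(u)$, and
hence of every single term $h_j$.\\
(ii) If $B(v_a\otimes v_b)=f_{ab}\,v_b\otimes v_a$ for an orthonormal basis
$\{v_a\}$ and scalars $f_{ab}$, then there is no massive vacuum.
\end{thm}

\begin{thm}\label{thm:deform}
Let $R(u;s)$, $0\leq s\leq 1$, be a smooth family of unitary $R$-matrices with a
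common period, and let $\G(s)$ be the set of periodic ground states at $s$.
There are automorphisms $\sigma_s$, generated as in (A) by a localized family,
such that
\begin{equation}
\G(s)=\{\omega\circ\sigma_s\mid\omega\in\G(0)\}.
\end{equation}
This bijection matches massive vacua with massive vacua.
\end{thm}

\begin{cor}\label{cor:crystal}
In theorem \ref{thm:deform} suppose that
$R(u;0)\,v_a\otimes v_b=e^{-iuE(a,b)}v_a\otimes v_b$ in an orthonormal basis.
Give the arrow $a\to b$ the weight $E(a,b)$. Suppose that the simple cycles of
least mean weight, loops included, have no common vertices, and let $m$ be their
total length. Then for every $s$ the set $\G(s)$ is the convex hull of exactly
$m$ massive vacua.
\end{cor}

\subsection{Proof}

The following lemma says that an energy current is bounded by the speed times
the excess energy.

\begin{lem}\label{lem:transport}
Let $\sigma$ be an automorphism commuting with $\tau$, let $b=b^*\in\A$, and let
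$w_-\leq 0\leq w_+$. Assume that\\
(a) $\sigma(h_j)=h_j+b_{j+1}-b_j$,\\
(b) $\phi(\sigma(b))=\phi(b)$ for every invariant state $\phi$,\\
(c) the distance from $\sigma^n(b)$ to $\A_{[w_-n,w_+n]}$ tends to $0$.\\
Then for every $\omega\in\G$ and every invariant state $\phi$,
\begin{equation}
w_-(\phi(h)-\varepsilon_0)\leq\phi(b)-\bar{\omega}(b)\leq w_+(\phi(h)-\varepsilon_0).
\end{equation}
\end{lem}

\noindent{\it Proof.}
Set $S=\sum_{x\leq j<y}h_j$. Repeating a lowest eigenvector of $S$ along the chain
gives a periodic state, so $S\geq(y-x)\varepsilon_0-2\|h\|$. By (a),
\begin{equation*}
\sigma^n(S)=S+\sum_{k=0}^{n-1}\sigma^k(b_y-b_x).
\end{equation*}
Let $\phi_\pm$ be invariant states, and let $\psi$ be the product of $\phi_-$ on
$\A_{(-\infty,0]}$ and $\phi_+$ on $\A_{[1,\infty)}$.
Take $x=-\lceil w_+n\rceil$ and $y=\lceil -w_-n\rceil+1$.
By (c), for $k<n$ the elements $\sigma^k(b_x)$ and $\sigma^k(b_y)$ lie in the left
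and the right half chain respectively, up to errors whose sum over $k$ is $o(n)$.
By (b) we have $\phi_\pm(\sigma^k(b))=\phi_\pm(b)$. Hence
\begin{equation*}
\psi(\sigma^n(S))=n\{w_+\phi_-(h)-w_-\phi_+(h)+\phi_+(b)-\phi_-(b)\}+o(n).
\end{equation*}
The left side is at least $n(w_+-w_-)\varepsilon_0-O(1)$. So
\begin{equation*}
\phi_-(b)-\phi_+(b)\leq w_+(\phi_-(h)-\varepsilon_0)-w_-(\phi_+(h)-\varepsilon_0).
\end{equation*}
It remains to take $(\phi_-,\phi_+)=(\bar{\omega},\phi)$ and $(\phi,\bar{\omega})$.
\hfill$\square$

\step{Proof of theorem \ref{thm:lorentz}: positivity.}
We apply lemma \ref{lem:transport} to $\sigma=\tau_u$ and $b=h(u)$.
Condition (a) is (\ref{ctm2}), and (b) follows from lemma \ref{lem:zero}.
Condition (c) holds with a finite $w_+$ by (A), and with $w_-=0$ by the second
formula of (\ref{ctm2}). Hence $\phi(h(u))\geq\bar{\omega}(h(u))$ for every
invariant $\phi$. By (B), $\omega$ is a ground state of $h(u)$, and of $\nu(w,u)$
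for $w\leq u$. So $\omega\circ\gamma_u=\omega$ by (\ref{ctm4}).

Set $\omega_s=\omega\circ\beta_s$. If $\tau^\ell$ fixes $\omega$, then
$\omega_s\circ\tau^\ell=\omega\circ\gamma_s^\ell\tau^\ell\beta_s=\omega_s$.
For $A\in\E$ and $A_s=\beta_{-s}(A)$, formula (\ref{ctm3}) gives
\begin{equation}
\langle A\Omega,H(s+u)A\Omega\rangle=-i\omega_s(A_s^*\delta_{h(u)}(A_s)).\label{shift}
\end{equation}
The case $u=0$ shows that $\omega_s\in\G$.

\step{Proof of (\ref{harnack}).}
The derivative of (\ref{ctm2}) at $u=0$ gives $\delta_h(h_j)=h_j'(0)-h_{j-1}'(0)$.
So condition (a) holds for
\begin{equation*}
\sigma=e^{\delta_h},\qquad b=\int_0^1e^{t\delta_h}(h_{-1}'(0))\,dt.
\end{equation*}
By lemma \ref{lem:zero}, $\phi(e^{t\delta_h}h(u))=\phi(h(u))$ for invariant $\phi$.
Its derivative in $u$ gives (b), and also $\phi(b)=\phi(h'(0))$.
By lemma \ref{lem:A1}, condition (c) holds with $w_\pm=\pm w$ for every $w>c$.
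Therefore
\begin{equation*}
|\phi(h'(0))-\bar{\omega}(h'(0))|\leq c\,(\phi(h)-\varepsilon_0).
\end{equation*}
By (B), every element of $\G$ is a ground state of both $ch+h'(0)$ and $ch-h'(0)$.
We apply this to $\omega_s$ and differentiate (\ref{shift}) at $u=0$.
The function $f(s)=\langle A\Omega,H(s)A\Omega\rangle$ then satisfies
$|f'(s)|\leq cf(s)$ for all $s$. This proves (\ref{harnack}).

\step{Proof of theorem \ref{thm:lorentz}: massive vacua.}
Let $\omega$ be a massive vacuum with gap $m$. By (\ref{ctm3}) the Hamiltonian of
$\omega_s$ is unitarily equivalent to $H(s)$. So $\omega_s$ is a massive vacuum by
(\ref{harnack}). It is therefore enough to prove
$\partial_s\omega_s(A)|_{s=0}=0$ for every massive vacuum and every local $A$.
We may assume $\omega(A)=0$.

Take a real Schwartz function $f$ with $\int f=1$ whose Fourier transform is
supported in $(-m,m)$. Set $C=\int f(t)e^{t\delta_h}(A)\,dt$.
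Then $C\Omega=C^*\Omega=0$, and $\omega_s(C)=\omega_s(A)$ because $\omega_s\in\G$.
By lemma \ref{lem:A1} we can write $C=\sum_rC^{(r)}$ with $C^{(r)}\in\A_{[-r,r]}$,
where $\|C^{(r)}\|$ decays faster than any power of $r$.
We have $\partial_s\beta_s(C^{(r)})=\beta_s(i\sum_jj[h_j,C^{(r)}])$, which has norm
$O(r^2\|C^{(r)}\|)$. So we may differentiate term by term:
\begin{equation*}
\partial_s\omega_s(C)|_{s=0}=i\sum_jj\,\omega([h_j,C])=0.
\end{equation*}
This completes the proof of theorem \ref{thm:lorentz}.

\step{Proof of theorem \ref{thm:gap}.}
Since $R(p)$ is a scalar, we have $\tau_p=\tau_0$. Conjugation by $\beta_{-p/2}$
gives $\gamma_{p/2}=\gamma_{-p/2}$. Set $\nu=\nu(-p/2,p/2)$.
By (\ref{ctm4}) we have $e^{\delta_\nu}=\id$. Hence $e^{iH_\nu}=1$, that is,
\begin{equation}
{\rm Spec}\,H_\nu\subset 2\pi{\bf Z}_{\geq 0}.
\end{equation}
Integrating (\ref{harnack}), we get
\begin{equation}
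c_-H\leq H_\nu\leq c_+H,\qquad c_\pm=\int_{-p/2}^{p/2}e^{\pm c|u|}du.\label{compare}
\end{equation}
So $H$ and $H_\nu$ have the same kernel, and on its orthogonal complement
$H\geq 2\pi/c_+$. Since $c_+=2(e^{cp/2}-1)/c$, this is (\ref{gap}).

\step{Proof of theorem \ref{thm:massless}.}
Let $\omega$ be a massive vacuum with gap $m$. Define unitary operators by
$\Gamma(u)A\Omega=\gamma_u(A)\Omega$. We first find $\kappa>0$ such that
\begin{equation}
\int_0^1\|\Gamma(u+s)\xi-\Gamma(u)\xi\|^2ds\geq\kappa\|\xi\|^2
\qquad(u\in{\bf R},~\xi\perp\Omega).\label{rotate}
\end{equation}
Since $\omega\circ\beta_u=\omega$, we have $H(u)\geq m$ on $\Omega^\perp$ for every $u$.
By (\ref{ctm4}), $\Gamma(u+s)=\Gamma(u)\exp(iH_{\nu(u,u+s)})$.
The unitary groups of $H(u)$ and of the $H_{\nu(u,u+s)}$, $s\in[0,1]\cap{\bf Q}$,
commute. On $\Omega^\perp$ we represent these operators simultaneously as
multiplication by functions $E$ and $\Theta(s)$.
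By (\ref{harnack}), almost everywhere $E\geq m$ and
\begin{equation*}
e^{-c}E\,(s'-s)\leq\Theta(s')-\Theta(s)\leq e^{c}E\,(s'-s)\qquad(s<s').
\end{equation*}
So $\Theta$ extends to a Lipschitz function on $[0,1]$. By strong continuity
$e^{i\Theta(s)}$ represents $\Gamma(u)^{-1}\Gamma(u+s)$ for all $s$.
A change of variable gives
\begin{equation*}
\int_0^1|e^{i\Theta(s)}-1|^2ds\geq\frac{2(\Theta(1)-\sin\Theta(1))}{e^cE}
\geq 2e^{-2c}\Big(1-\frac{\sin\Theta(1)}{\Theta(1)}\Big).
\end{equation*}
Since $\Theta(1)\geq e^{-c}m$, this proves (\ref{rotate}).
Taking $\xi=A\Omega-\omega(A)\Omega$, we conclude:
\begin{equation}
\mbox{if $\gamma_u(A)\Omega$ converges in norm as $u\to\infty$, then
$A\Omega\in{\bf C}\Omega$.}\label{criterion}
\end{equation}

For $A\in\A_{[1,2]}$ we have $\gamma_u(A)=\gamma_u^{(2)}((R_0R_1)^*AR_0R_1)$, and
$\gamma_u^{(2)}$ fixes $\A_{[0,1]}$ pointwise. The limit $u\to\infty$ of (\ref{YBE})
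shows that $(B_0B_1)^*R_1(w)B_0B_1$ is a scalar multiple of $R_0(w)$.
Hence $\gamma_u(R_1(w))$ converges. The same holds on every bond, and
(\ref{criterion}) proves (i).

Now let $B$ be as in (ii). For $A$ acting on the site $1$ we have
$\gamma_u(A)=\gamma_u^{(1)}(R_0^*AR_0)$, and $\gamma_u^{(1)}$ fixes $\tau^{-1}(A)$.
If $A$ is diagonal, then $B_0^*AB_0=\tau^{-1}(A)$, so $\gamma_u(A)$ converges.
By (\ref{criterion}) at every site, $\omega$ is a product state $\otimes_jv_{a_j}$.
By (i), $\Omega$ is an eigenvector of each $B_j$, so all $a_j$ equal one index $a$.
By (i) again, we may change the phase of $R(u)$ so that it fixes $v_a\otimes v_a$.
Then $R(u)\to B$, with $B$ normalized by $f_{aa}=1$.
Take $b\neq a$ and let $A$ be the matrix unit $E_{ba}$ at the site $1$. Then
\begin{equation*}
R_0^*AR_0\Omega=R_0^*A\Omega\longrightarrow\bar{f}_{ba}\,\tau^{-1}(A)\Omega.
\end{equation*}
By (i), $\gamma_u^{(1)}$ fixes $\omega$. So $X\Omega\mapsto\gamma_u^{(1)}(X)\Omega$ is
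an isometry, and it fixes the vector on the right.
Hence $\gamma_u(A)\Omega$ converges. But $A\Omega$ is a unit vector orthogonal
to $\Omega$. This contradicts (\ref{criterion}) and proves (ii).

\step{Proof of theorem \ref{thm:deform}.}
Let $\nu=\nu_s$ be as in the proof of theorem \ref{thm:gap}.
By (\ref{compare}) each $\omega\in\G(s)$ is a ground state of $\nu-c_-h$. So
$\phi(\nu)-\bar{\omega}(\nu)\geq c_-(\phi(h)-\varepsilon_0)$ for invariant $\phi$.
Hence $\G(s)$ is exactly the set of periodic ground states of $\nu_s$.

By section 3.2, $\dot{\nu}=\partial_s\nu_s$ is a localized family. So are
\begin{equation*}
b(s)=\int_0^1e^{t\delta_\nu}(\dot{\nu})\,dt,\qquad
a(s)=\int_0^1t\,e^{t\delta_\nu}(\dot{\nu})\,dt.
\end{equation*}
We differentiate $e^{\delta_\nu}=\id$ in $s$ by Duhamel's formula, and get
$\delta_b=0$. So $\phi(b)$ does not depend on the invariant state $\phi$.
Integration by parts gives $\delta_\nu(a)=\dot{\nu}-b$.
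Invariance of $\phi$ gives $\phi(\delta_\nu(a))=-\phi(\delta_a(\nu))$.
Define $\sigma_s$ by $\partial_s\sigma_s=\sigma_s\delta_{a(s)}$, $\sigma_0=\id$. Then
\begin{equation*}
\partial_s\phi(\sigma_s(\nu_s))=(\phi\circ\sigma_s)(\delta_a(\nu)+\dot{\nu})
=(\phi\circ\sigma_s)(b)
\end{equation*}
does not depend on $\phi$. By lemma \ref{lem:zero} we obtain
$\sigma_s\delta_{\nu_s}\sigma_s^{-1}=\delta_{\nu_0}$.
This gives the bijection. It also shows that $H_{\nu_s}$ for $\omega\circ\sigma_s$
is unitarily equivalent to $H_{\nu_0}$ for $\omega$.
The last assertion follows from (\ref{compare}).

\step{Proof of corollary \ref{cor:crystal}.}
It suffices to treat $s=0$. In an invariant state, the distribution of the pair
of indices on a bond has equal marginals. So it is a convex combination of
uniform distributions on simple cycles, and the energy is least exactly when only
minimal cycles occur. There are $m$ two-sided paths along the minimal cycles, and
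any two of them differ at every site. Hence $\G(0)$ is the convex hull of the
corresponding $m$ product states.

A nontrivial finite modification of such a path uses an arrow outside the minimal
cycles. We close a long piece of it into a closed walk and split this walk into
simple cycles. This shows that the modification has strictly larger energy.
These modifications, together with the path itself, form an eigenbasis of $H$.
So ${\rm Ker}\,H={\bf C}\Omega$, and theorem \ref{thm:gap} gives the gap.
\hfill$\square$

\section{Vertex operator}

In this section we show that every massive vacuum carries vertex operators with
the commutation relation assumed in \cite{JM}.

\subsection{Vertex operator and correlation function}

Let $\omega$ be a massive vacuum. It is pure, since the commutant of $\A$ preserves
${\rm Ker}\,H$ \cite[Proposition 5.3.19]{BR}.
We use the following theorem of Hastings and Matsui \cite{Hastings, Matsui}:
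in a pure ground state of a finite range interaction for which $0$ is a simple
isolated eigenvalue, each half chain generates a factor of type I.
Thus $\A_{[l,\infty)}$ generates the algebra of bounded operators on a Hilbert
space $\HH_l$, on which $\omega$ is given by a density matrix $\varrho_l$.
Splitting off the site $l$ gives a unitary map
\begin{equation}
\Phi_l=\sum_av_a\otimes\Phi_{l,a}:\HH_l\longrightarrow V\otimes\HH_{l+1}.
\end{equation}
By construction the correlation functions on the sites $1,\ldots,n$ are the traces
\begin{equation}
\omega(E_{a_1b_1}\otimes\cdots\otimes E_{a_nb_n})=
{\rm Tr}_{\HH_1}\big(\varrho_1\Phi_{1,a_1}^*\cdots\Phi_{n,a_n}^*
\Phi_{n,b_n}\cdots\Phi_{1,b_1}\big).
\end{equation}

\begin{thm}\label{thm:vertex}
There is a self-adjoint operator $D_l$ on $\HH_l$, commuting with $\varrho_l$, such
that $\Ad e^{iuD_l}$ implements $\beta_u^{(l)}$. The unitary operators
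\begin{equation}
\Phi_l(u)=(1\otimes e^{iuD_{l+1}})\,\Phi_l\,e^{-iuD_l}
\end{equation}
satisfy
\begin{equation}
R(u_1-u_2)\,\Phi_{l+1}(u_1)\Phi_l(u_2)=
\kappa_l(u_1-u_2)\,\Phi_{l+1}(u_2)\Phi_l(u_1),\label{exchange}
\end{equation}
where $\kappa_l$ is a scalar function of modulus one.
If $R$ has the period $p$, then the spectrum of $D_l$ lies in a translate of
$\frac{2\pi}{p}{\bf Z}$.
\end{thm}

We do not prove that $\varrho_l$ is an exponential of $D_l$. In \cite{Baxter, JM}
that step uses crossing symmetry, which is not assumed here.
Nor do we identify $\HH_l$ with a highest weight module or with the Fock-Wakimoto
module of \cite{Kojima}.

\subsection{Proof}

The group $\tau^{l-1}\beta_u\tau^{1-l}$ is generated by $\sum_j(j-l+1)h_j$, in which
the bond $(l-1,l)$ is absent. So it preserves $\A_{[l,\infty)}$ and acts there as
$\beta_u^{(l)}$. It fixes $\omega$, by theorem \ref{thm:lorentz} for a translate of
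$\omega$. Hence $\beta_u^{(l)}$ extends to a weakly continuous group of
automorphisms of the bounded operators on $\HH_l$ which fixes $\varrho_l$.
Such a group has the form $\Ad e^{iuD_l}$.

We identify $\HH_l=V\otimes\HH_{l+1}=V\otimes V\otimes\HH_{l+2}$ by $\Phi_l$ and
$\Phi_{l+1}$. Then $\Phi_l(u)$ becomes $W_l(u)=e^{iuD_{l+1}}e^{-iuD_l}$, and
$\gamma_u^{(l)}=\Ad W_l(u)^*$ by (\ref{ctm1}).
By definition $\gamma_u^{(l)}=\gamma_u^{(l+1)}\circ\Ad R_l(u)^*$.
Irreducibility gives $R_l(u)W_{l+1}(u)=\kappa_l(u)W_l(u)$.
We put $u=u_1-u_2$, multiply on the left by $e^{iu_2D_{l+2}}$ and on the right by
$e^{-iu_2D_l}$, and obtain (\ref{exchange}).

If $R(p)$ is a scalar, then $\gamma_p^{(l)}=\id$ for all $l$. By (\ref{ctm1}),
$\beta_p^{(l)}$ does not depend on $l$. It fixes any given local element when $l$
is large, so it is the identity. Hence $e^{ipD_l}$ is a scalar.
\hfill$\square$

\section{Examples}

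In this section we apply the theorems to some standard solutions.
We fix $0<q<1$ and set
\begin{equation}
\langle a\rangle=\frac{1-zq^a}{z-q^a},\qquad z=e^{iu}\ \mbox{ or }\ z=e^{-iu}.
\end{equation}
For real $a\neq 0$ this function has modulus one and equals $1$ at $u=0,2\pi$.
The two choices of $z$ give the two signs of $h$.

\subsection{Massive chains}

\step{The superalgebra $U_q(\widehat{sl}(N|1))$.}
Let $V=V_\alpha$ be the $2^N$-dimensional typical representation used in
\cite{Kojima}, with $\alpha>0$. It is unitary, and $V\otimes V$ is an orthogonal sum
of $N+1$ irreducible $U_q(sl(N|1))$-modules, with projections $P_j$.
The $R$-matrix is \cite{DGLZ}
\begin{equation}
R(u)=\sum_{j=0}^N\langle 2\alpha\rangle\langle 2\alpha+2\rangle\cdots
\langle 2\alpha+2j-2\rangle P_j.
\end{equation}
It is even, so the graded Yang-Baxter equation in braid form is (\ref{YBE}).
Theorem \ref{thm:gap} applies with $p=2\pi$, for all $N,\alpha,q$ and both signs.
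For $z=e^{iu}$, the product of highest weight vectors is one of the ground states.
In the same way the theorem applies to every representation of a quantum affine
algebra or superalgebra, twisted or not, whose $R$-matrix is rational in $z$,
equals $1$ at $z=1$, and has Hermitian $h$.

\step{A crystal which is not perfect.}
Let $V$ be the vector representation of $U_q(C_n^{(1)})$, $n\geq 2$.
Its crystal is not perfect \cite{HKKOT}. The $R$-matrix is \cite{Jimbo}
\begin{equation}
R(u)=P_{2\varpi_1}+\langle 2\rangle P_{\varpi_2}+\langle 2n+2\rangle P_0,
\end{equation}
and we take $z=e^{-iu}$. In an orthonormal weight basis the orthogonal projections
are rational in $q^{1/2}$ and bounded. So they are smooth in $q^{1/2}\in[0,1)$.
At $q=0$, with a suitable numbering of the basis, $P_{2\varpi_1}$ projects onto the
span of the $v_a\otimes v_b$ with $a\geq b$ \cite{KaNa}.
Thus $E(a,b)=-1$ for $a<b$, and $E(a,b)=0$ otherwise.
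The only minimal cycle is $1\to 2\to\cdots\to 2n\to 1$.
By corollary \ref{cor:crystal}, for every $0<q<1$ this chain has exactly $2n$
pure periodic ground states. They are massive vacua, and translation permutes them
cyclically.

\step{Elliptic chains.}
By proposition \ref{prop:unitary}, theorem \ref{thm:gap} applies to every regular
elliptic solution with Hermitian $h$. This includes the XYZ chain with distinct
$|J_x|,|J_y|,|J_z|$ \cite{Baxter}. It also includes Belavin's ${\bf Z}_n$-symmetric
chains \cite{Belavin} and their fusions, wherever they are Hermitian.

\subsection{Massless chains}

Let $V$ be the spin $S$ representation of $SU(2)$, and let $P_j$ project onto total
spin $j$. The rational $R$-matrix \cite{KRS}
\begin{equation}
R(u)=\sum_{j=0}^{2S}\ \prod_{k=j+1}^{2S}\frac{k+iu}{k-iu}\,P_j
\end{equation}
tends to $\sum_j(-1)^{2S-j}P_j$, which is the permutation.
By theorem \ref{thm:massless}, the Takhtajan-Babujian chain
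\cite{Takhtajan, Babujian} has no massive vacuum of any period, for any $S$.
For $S=1$ this is the chain
\begin{equation}
\frac{1}{2}\sum_j\big({\bf S}_j\cdot{\bf S}_{j+1}-({\bf S}_j\cdot{\bf S}_{j+1})^2\big),
\end{equation}
to which the Lieb-Schultz-Mattis argument does not apply.
The same conclusion holds for every Hermitian chain whose $R$-matrix tends to the
permutation or to the graded permutation. It also holds for the XXZ chain with
$|\Delta|<1$, whose $R$-matrix has a limit of the form in
theorem \ref{thm:massless} (ii).

\begin{appendix}

\section{Propagation estimates}

This appendix proves the two estimates used above. The first is the
one-dimensional form of the Lieb-Robinson bound \cite{LR, CL}.
Let $k_j(t)$ be finitely many piecewise continuous Hermitian operators, with
$k_j(t)$ acting on the sites $j,j+1$ and $\|k_j(t)\|\leq J_j$.
For $t\geq 0$ let $A(t)$ be the solution of
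\begin{equation}
\partial_tA(t)=i\sum_j[k_j(t),A(t)],\qquad A(0)=A.
\end{equation}
Inverses and compositions of such evolutions are evolutions of the same kind.

\begin{lem}\label{lem:A1}
Let $A\in\A_{(-\infty,x]}$, and let $A^{(r)}(t)\in\A_{(-\infty,x+r]}$ be the solution
obtained after deleting the $k_j$ with $j\geq x+r$. For $r\geq 1$,
\begin{equation}
\|A(t)-A^{(r-1)}(t)\|\leq\|A\|\,\frac{(2t)^r}{r!}\,J_xJ_{x+1}\cdots J_{x+r-1}.
\end{equation}
The mirror image of this estimate also holds. If all $J_j=\|h\|$, the right side
is at most $\|A\|(ct/r)^r$.
\end{lem}

\noindent{\it Proof.}
The difference $Z(t)=A(t)-A^{(r-1)}(t)$ satisfies
\begin{equation*}
\partial_tZ=i\sum_j[k_j,Z]+i[k_{x+r-1},A^{(r-1)}].
\end{equation*}
The first term generates isometries, so $\|Z(t)\|$ is at most the integral of the
norm of the second term. For $r=1$ that norm is at most $2J_x\|A\|$.
For $r\geq 2$, the operator $k_{x+r-1}$ commutes with $A^{(r-2)}$, so the norm is at
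most $2J_{x+r-1}\|A^{(r-1)}-A^{(r-2)}\|$. We conclude by induction on $r$, applying
the hypothesis to the truncated system.
\hfill$\square$

\begin{lem}\label{lem:A2}
For $J,T>0$ there is a constant $C$ with the following property.
Suppose $J_j\leq J(|j|+1)$, $t\leq T$, $x\geq 1$ and $A\in\A_{[-x,x]}$.
Then $A(t)$ is within $C2^{-x}\|A\|$ of an element of $\A_{[-Cx,Cx]}$ which does not
depend on the $k_j$ with $|j|>Cx$.
\end{lem}

\noindent{\it Proof.}
First let $t\leq 1/(16J)$. We apply lemma \ref{lem:A1} with $r=x$ on the right and
then on the left. Each error is at most
\begin{equation*}
(2Jt)^x\binom{2x+1}{x}\|A\|\leq 2^{-x}\|A\|.
\end{equation*}
The truncated solution has the same norm as $A$, lies in $\A_{[-2x,2x]}$, and
involves only the bonds inside $[-2x,2x]$.
For general $t$ we repeat this $\lceil 16JT\rceil$ times, doubling $x$ each time.
\hfill$\square$

\end{appendix}

\end{document}
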